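\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\overline{\mathbb F}_p}
\newcommand{\cO}{\mathcal O}
\newcommand{\cV}{\mathcal V}
\newcommand{\cL}{\mathcal L}
\newcommand{\cK}{\mathcal K}
\newcommand{\Mb}{\overline{\mathcal M}}
\newcommand{\SL}{\mathbf{SL}}
\newcommand{\Par}{\mathrm{Par}}
\newcommand{\sS}{\mathsf S}
\newcommand{\ep}{\varepsilon}

\begin{document}
\title{Canonical key formula for moduli of vector bundles on curves}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\textbf{Abstract.} We prove a key formula for non-abelian theta functions, over $\Z$ and with metrics, in every rank $n\geq2$, level $k\geq1$ and genus $g\geq2$. Let $\cV$ be the sheaf of theta functions of level $k$ for $\SL_n$-bundles on a family of stable curves. We obtain two results: (i). $\cV$ defines a vector bundle on $\Mb_g$ over $\Z$, and a power of $\det\cV$, corrected by the Hodge bundle and the boundary, has a canonical trivialization; (ii). for the projectively flat unitary metric on $\cV$, this trivialization has constant norm, which we compute in terms of the values $\Gamma(j/(n+k))$. This gives the Arakelov degree of the lattice of non-abelian theta functions of every curve with stable reduction over a number field.

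\section{Introduction}
Let $\pi:A\to S$ be a projective abelian scheme with Hodge line bundle $\omega$, and let $L$ be a symmetric, rigidified, relatively ample line bundle on $A$. The theta functions form a vector bundle $\pi_*L$, of rank $d$ say. Moret-Bailly's key formula \cite{MB} computes its determinant. After the work of Faltings--Chai and Maillot--R\"ossler \cite{MR}, it was put in the following form in \cite{Ta}.

\begin{thm}(Tang)\label{abelian}
The twelfth power of $\det(\pi_*L)^{2}\otimes\omega^{d}$ has a trivialization compatible with base change. For suitable canonical metrics, some power of this bundle is isometrically trivial.
\end{thm}

Over a number field the metric key formula says that the Arakelov slope of $\pi_*L$ is $-\frac12$ times the Faltings height, up to a normalizing constant (cf.~\cite{Bo}).

We now replace the Jacobian of a curve by its moduli of vector bundles. Fix $n\geq2$, $k\geq1$, and put
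\[
\kappa=n+k,\qquad c=k(n^2-1)/\kappa .
\]
For a stable curve $X/S$ of genus $g\geq2$, the stack of $\SL_n$-bundles on $X$ carries the line bundle $\cL=\det R\Gamma(E)^{-1}\otimes\det R\Gamma(\cO)^n$, which is rigidified at the trivial bundle. Let $\cV(X/S)$ be the direct image of $\cL^k$ on $S$.

Let $P$ be the weight lattice of $\SL_n$, with roots of square length $2$, and let $P_k$ be the set of dominant weights of level at most $k$. Put $h_\mu=(\mu,\mu+2\rho)/2\kappa$ and
\[
\sS(\xi)=(n\kappa^{n-1})^{-1/2}\prod_{\alpha>0}2\sin\frac{\pi(\xi,\alpha)}{\kappa}\qquad(\xi\in P).
\]
The Verlinde numbers are
\[
d_g(\lambda_1,\dots,\lambda_m)=\sum_{\xi\in\rho+P_k}\sS(\xi)^{2-2g}\prod_i\chi_{\lambda_i}(e^{2\pi i\xi/\kappa}),
\]
where $\chi_\lambda$ is the irreducible character of highest weight $\lambda$. Over $\C$ the rank of $\cV$ is $d=d_g(\emptyset)$. Denote by $\omega$ the Hodge line bundle on $\Mb_g$ and by $\delta_i$ the boundary divisors. Put
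\[
b_0=\sum_{\mu\in P_k}h_\mu d_{g-1}(\mu,\mu^*),\qquad b_i=\sum_{\mu\in P_k}h_\mu d_i(\mu)d_{g-i}(\mu^*)\quad(1\leq i\leq g/2),
\]
\[
\Delta=(\det\cV)^{2n\kappa}\otimes\omega^{n\kappa cd}\otimes\cO\Big(-2n\kappa\sum b_i\delta_i\Big).
\]

\begin{thm}(Marian--Oprea--Pandharipande \cite{MOP})
On $\Mb_g(\C)$, the rational first Chern class of $\Delta$ is zero.
\end{thm}

The proof rests on the theory of conformal blocks \cite{TUY} in characteristic zero.

\textbf{Question A:} Is $\cV$ a vector bundle over $\Z$, and is $\Delta$ canonically trivial there?

Over $\C$, the bundle $\cV$ has a projectively flat connection, which is unitary by the work of Andersen and Ueno \cite{AU}. We normalize the resulting metric by requiring that the partition function tend to $1$ at a totally degenerate curve (Definition~\ref{metric}).

\textbf{Question B:} What is the class of $\overline\Delta$ in the arithmetic Picard group?

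To answer this, put
\[
f(a)=\frac1\kappa\sum_{j=1}^{\kappa-1}\sin\Big(\frac{2\pi aj}{\kappa}\Big)\log\Gamma\Big(\frac j\kappa\Big),
\]
\begin{equation}\label{const}
C(n,k,g)=(1-g)\sum_{\xi\in\rho+P_k}\sS(\xi)^{1-2g}\sum_{\alpha>0}\ \sum_{a}f(a)\,\sS(\xi+a\alpha)\cot\frac{\pi((\xi,\alpha)+a)}{\kappa},
\end{equation}
where $1\leq a\leq\kappa-1$ and $a\neq\kappa-(\xi,\alpha)$. Here is the main result.

\begin{thm}\label{main}
Let $n\geq2$, $k\geq1$ and $g\geq2$.

(i). $\cV$ is a vector bundle of rank $d$ on $\Mb_g$ over $\Z$. Its pull-back to any reduced scheme $S$ flat over $\Z$ is $\cV(X/S)$. The line bundle $\Delta$ has a nowhere vanishing section $\eta$ over $\Z$, unique up to sign.

(ii). At every point of $\mathcal M_g(\C)$ we have $\|\eta\|=\exp(-2n\kappa\,C(n,k,g))$.
\end{thm}

Taking Arakelov degrees gives an arithmetic Verlinde formula.

\begin{cor}
Let $K$ be a number field and let $X/\cO_K$ be a stable curve of genus $g\geq2$ with smooth generic fibre. Then
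\[
\frac{\widehat{\deg}\,\overline{\cV}(X/\cO_K)}{[K:\Q]}=-\frac{cd}{2}\,h_{\rm Fal}(X)+\sum_{v,i}b_i\,\delta_{i,v}\frac{\log Nv}{[K:\Q]}+C(n,k,g).
\]
Here $h_{\rm Fal}(X)=\widehat{\deg}\,\overline\omega/[K:\Q]$, and $\delta_{i,v}$ counts the nodes of type $i$ at the finite place $v$ with their thickness.
\end{cor}

For $k=1$ all the terms of (\ref{const}) vanish. In general they do not. For instance,
\[
C(2,3,2)=2\log\frac{\Gamma(1/5)\,\Gamma(3/5)^3}{\Gamma(4/5)\,\Gamma(2/5)^3}=0.353\ldots
\]
So, in contrast with Theorem~\ref{abelian}, the class of $\overline\Delta$ can have infinite order. We know of no earlier computation of this class. Our results concern $\SL_n$ only, and the flat metric rather than the $L^2$-metric. We do not claim that every theta function in characteristic $p$ lifts.

For (i) we construct enough theta functions modulo each prime. This adapts to characteristic $p$ the enumerative method of Belkale \cite{Be} and Marian--Oprea \cite{MO1}; see also \cite{Ou}. For (ii) we show that ranks and Arakelov degrees together define a deformation of the fusion algebra over the dual numbers, and we diagonalize it. Frobenius algebras have been used in a similar way to record signatures and Hodge numbers of conformal blocks, by Deroin--March\'e, Belkale--Fakhruddin--Mukhopadhyay and Godfard (see \cite{Go} and its references). The Gamma function enters through the classical four-point computation of Knizhnik--Zamolodchikov \cite{KZ}. For $n=2$, the resulting structure constants are those found in physics by Zamolodchikov--Fateev \cite{ZF}.

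\section{Non-abelian theta functions over $\Z$}

\subsection{The sheaves $\cV_{\vec\lambda}$}
Write $P=\Z^n/\Z(1,\dots,1)$, with generators $e_1,\dots,e_n$. Put $e_I=\sum_{i\in I}e_i$ and $\varpi_r=e_1+\dots+e_r$, so that $\varpi_0=\varpi_n=0$. Every $\lambda\in P_k$ can be written as $\varpi_{r_1}+\dots+\varpi_{r_k}$ with $0\leq r_a\leq n$. We say that $(r_a)$ \emph{represents} $\lambda$.

Let $(X/S,x_1,\dots,x_m)$ be a pointed stable curve and let $\vec\lambda\in P_k^m$. Let $\Par(X)$ be the stack of $\SL_n$-bundles $E$ with, for each $i$, a complete flag of quotients $E_{x_i}\to Q_{i,r}$ of ranks $r$. It is smooth over $S$. Its geometric fibres are irreducible, and their invertible functions are constant. If $(r_{ia})_a$ represents $\lambda_i$, put
\[
\cL_{\vec\lambda}=\cL^k\otimes\bigotimes_{i,a}\det Q_{i,r_{ia}},
\]
and let $\cV_{\vec\lambda}(X/S)$ be its direct image on $S$.

Suppose that $X$ is obtained from smooth curves $X_v$ by identifying pairs of points $y_e,z_e$. A bundle on $X$ is given by bundles on the $X_v$, framed at these points, and by gluing matrices $\tau_e\in\SL_n$ from $E_{y_e}$ to $E_{z_e}$. In characteristic zero we may decompose a section $s$, as a function of the $\tau_e$, by the Peter--Weyl theorem. We say that $s$ has \emph{colour} $\vec\mu=(\mu_e)$ if it is a matrix coefficient of $\bigotimes V_{\mu_e}$.

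For such an $s$, take the $\tau_e$ diagonal and let $\Phi(s)$ be the coefficient of $\prod\tau_e^{\mu_e}$. This is a section on $\prod\Par(X_v)$. It has weight $\mu_e$ at $y_e$, for the flag given by the first coordinates, and weight $\mu_e^*$ at $z_e$, for the flag given by the last coordinates. Interchanging $y_e$ and $z_e$ changes $\Phi$ only by signs.

\begin{thm}(cf.~\cite{TUY,BL,Pa,BG,BF})\label{char0}
Over a field of characteristic zero, $\cV_{\vec\lambda}(X)$ has dimension $d_g(\vec\lambda)$. It is the direct sum of its parts of colour $\vec\mu$, where all $\mu_e\in P_k$, and
\[
\Phi:\cV_{\vec\lambda}(X)\longrightarrow\bigoplus_{\vec\mu}\bigotimes_v\cV(X_v)
\]
is an isomorphism. Here each $X_v$ carries the weights induced by $\vec\lambda$ and $\vec\mu$. Over $\Mb_{g,m}(\C)$, the sheaf $\cV_{\vec\lambda}$ is the bundle of conformal blocks. The map $\Phi$ is its factorization isomorphism, up to a scalar for each node which depends only on $\mu_e$.
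\end{thm}

Now let $F$ be a bundle of rank $k$ on $X$, with a basis of each $F_{x_i}$. These bases give a surjection $E\otimes F\to\bigoplus_{i,a}Q_{i,r_{ia}}$. Denote its kernel by $\cK(E,F)$. \'Etale locally on $S$ we have
\[
\det R\Gamma(\cK(E,F))^{-1}\cong\cL_{\vec\lambda}.
\]
Indeed, $F$ is locally an iterated extension of line bundles $\cO(D-D')$, with $D,D'$ relative effective divisors. Since $\det E$ is trivial, twisting by $D$ changes $\det R\Gamma(E)$ only by a line bundle from $S$.

\begin{defn}
If $\chi(\cK(E,F))=0$, the canonical section of $\det R\Gamma(\cK)^{-1}$ gives an element $\theta_F$ of $\cV_{\vec\lambda}(X/S)$, which we call a \emph{theta section}.
\end{defn}

The section $\theta_F$ vanishes at $E$ exactly when $H^0(\cK(E,F))\neq0$. A theta section on a geometric fibre, over a closed point with perfect residue field, extends to an \'etale neighbourhood of that point, because $F$ does.

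\subsection{Theta sections on a smooth curve}
Fix a prime $p$ and let $R$ be the ring of Witt vectors of $\F$.

\begin{prop}\label{smooth}
Let $X$ be a smooth pointed curve over $\F$. For any sequences representing the $\lambda_i$, the theta sections span a space of dimension at least $d_g(\vec\lambda)$.
\end{prop}

We regard $\lambda_i$ as the partition whose columns have lengths $r_{ia}$. We may assume that $n$ divides $\sum|\lambda_i|$, since otherwise $d_g(\vec\lambda)=0$. Let $W$ be a general bundle of rank $\kappa$ and degree $k(g-1)+\sum|\lambda_i|/n$, with general complete flags at the $x_i$. Call a \emph{solution} a subbundle $A\subset W$ of rank $n$ and degree $0$ such that each $A_{x_i}$ lies in the Schubert cell of $\lambda_i$.

\begin{lem}\label{count}
There are exactly $(\kappa/n)^gd_g(\vec\lambda)$ solutions $A_a$. For the induced flags, $H^0(\cK(A_a^\vee,W/A_b))$ vanishes if and only if $a=b$.
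\end{lem}

\begin{proof}
Take an orbifold curve over $X$ whose stabilizers at the $x_i$ have order at least $\kappa$ and prime to $p$. We view $W$ with its flags as a bundle on this orbifold. Let $\Omega$ be the canonical bundle of the orbifold and $\chi(\cdot,\cdot)$ its Euler form. By the usual description of the tangent space of a Schubert cell,
\[
H^j(\cK(A_a^\vee,W/A_b))={\rm Ext}^j(A_a,W/A_b),
\]
and the Euler characteristic is zero.

We first show that there is no non-zero $\phi:W\to W\otimes\Omega$ with $\phi^2=0$. This is a case of Laumon's count \cite{La}. Such a $\phi$, with image $I$, amounts to a filtration of $W$ with quotients $I'=I\otimes\Omega^{-1}$, $M$, $I$. For fixed classes of $I$ and $M$, these data form a stack of dimension
\[
-\chi(I,I)-\chi(M,M)-\chi(I,M)-\chi(I,I')-\chi(M,I').
\]
By Serre duality $\chi(I',\cdot)=-\chi(\cdot,I)$, so this number is $-\chi(W,W)$, the dimension of the stack of all $W$. Only finitely many classes occur over an open substack of finite type. Since $\phi$ can be rescaled, the claim follows. Consequently, for every saturated $B\subset W$,
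\[
{\rm Ext}^1(B,W/B)={\rm Hom}(W/B,B\otimes\Omega)^\vee=0 .
\]

Let $A\subset W$ be an orbifold subsheaf with the numerical class of a solution. Let $B$ be its saturation, and suppose that $T=B/A$ is not zero. Then
\[
\chi(B,W/B)=\chi(T,[W]-[A])-\chi(B,T)<0,
\]
because $[W]-[A]$ is numerically the class of a bundle and ${\rm Hom}(B,T)\neq0$. This contradicts the vanishing above. So all such subsheaves are solutions, and they satisfy ${\rm Hom}(A,W/A)={\rm Ext}^1(A,W/A)=0$. For $a\neq b$ the composite $A_a\to W\to W/A_b$ is not zero. This proves the second assertion.

Lift $X$ and $W$ to $R$. The Quot scheme of these subsheaves is proper and \'etale over $R$, so we may count in characteristic zero. On the ordinary Quot scheme of $X$, consider the Schubert degeneracy loci at the $x_i$. Any point of their intersection underlies an orbifold subsheaf as above. So they meet only at the solutions, where the Quot scheme is unobstructed and the intersection is transversal. The number of solutions is therefore the virtual integral of the product of Schur polynomials $\prod s_{\lambda_i}$ in the Chern roots of $A^\vee$.

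Write $\deg W=\kappa l-u$ with $u\geq0$. Twisting and deforming $W$ reduces the integral to the case of the trivial bundle, with an additional factor $c_n(A^\vee)^u$ (cf.~\cite{Ho,MO2}). The Vafa--Intriligator formula \cite{MO2} gives the value
\[
\sum_z(z_1\cdots z_n)^{u+k(g-1)}\prod_is_{\lambda_i}(z)\Big(\kappa^n\prod_{i<j}|z_i-z_j|^{-2}\Big)^{g-1},
\]
where $z$ runs over the sets of $n$ distinct roots of $Z^\kappa=(-1)^{n-1}$. We have $u+k(g-1)=\kappa l-\sum|\lambda_i|/n$ and $(z_1\cdots z_n)^\kappa=1$. Write $z=\zeta e^{2\pi i\xi/\kappa}$, with $\zeta$ a scalar and $\xi\in\rho+P_k$. The summand becomes
\[
(\kappa/n)^{g-1}\,\sS(\xi)^{2-2g}\prod_i\chi_{\lambda_i}(e^{2\pi i\xi/\kappa}).
\]
There are $n$ choices of $\zeta$ for each $z$, and $\kappa$ choices for each $\xi$. Hence the sum is $(\kappa/n)^gd_g(\vec\lambda)$.
\end{proof}

\begin{proof}(of Proposition~\ref{smooth})
Let $U$ be the span of the theta sections. Put $E_a=A_a^\vee$ and $F_a=W/A_a$. Let $J$ be the Jacobian of $X$, with principal polarization $\Theta$. As $N$ varies in $J$, the sections $\theta_{F_a\otimes N}$ form an element
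\[
\theta_a\in U\otimes H^0(J,\Theta_a),
\]
where $\Theta_a$ is a line bundle of class $nk\Theta$.

Choose line bundles $\vartheta_a$ of class $\Theta$ such that $\Theta_a\otimes[n]^*\vartheta_a$ is a bundle $\mathcal N$ independent of $a$. Then $h^0(\mathcal N)=(n\kappa)^g$. Let $Z_a$ be the scheme-theoretic fibre of $[n]$ over $\det E_a$. The bundle $[n]_*\cO_J$ is translation invariant, hence an iterated extension of line bundles algebraically equivalent to zero \cite{Mu}. So the evaluation map of $\vartheta_a\otimes[n]_*\cO_J$ is bijective away from finitely many theta divisors. After twisting all the $\vartheta_a$ by one general element of ${\rm Pic}^0(J)$, we may thus assume that $H^0([n]^*\vartheta_a)$ restricts injectively to $Z_a$ for every $a$.

We claim that the map
\[
\bigoplus_aH^0(J,[n]^*\vartheta_a)\longrightarrow U\otimes H^0(J,\mathcal N),\qquad(\sigma_a)\mapsto\sum\theta_a\sigma_a,
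\]
is injective. Restrict a relation to the family $(E_a\otimes N^{-1},N)$ parametrized by $N\in Z_a$. By Lemma~\ref{count}, $\theta_a$ is invertible on this family and the other $\theta_b$ vanish identically. Hence $\sigma_a=0$. Comparing dimensions gives $(\kappa/n)^gd_g(\vec\lambda)\,n^{2g}\leq(n\kappa)^g\dim U$, as required.
\end{proof}

\subsection{Theta sections on a nodal curve}
\begin{lem}\label{glue}
Let $X$ be obtained by gluing smooth curves $X_v$ over $\F$ or over $R$. Let $(r_{ea})_a$ represent $\mu_e\in P_k$. For each $v$, let $\theta_v$ be a theta section on $X_v$, formed with $(r_{ea})$ at $y_e$ and with $(n-r_{ea})$ at $z_e$. Then there is a linear combination $s$ of theta sections on $X$ such that

(i). $s$ is a matrix coefficient of $\bigotimes_{e,a}\wedge^{r_{ea}}\tau_e$;

(ii). for diagonal $\tau_e$, the coefficient of $\prod\tau_e^{\mu_e}$ in $s$ is $\prod\theta_v$.
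\end{lem}

\begin{proof}
Glue the bundles $F_v$ defining the $\theta_v$ by diagonal matrices $(u_{ea})_a$. We get a bundle $F_u$ on $X$. Let $y_{eia}$ and $z_{eia}$, for $1\leq i\leq n$ and $1\leq a\leq k$, be the coordinates of a section of $E\otimes F_v$ at the two branches of the node $e$. Then $\theta_{F_u}$ is a determinant which is alternating and multilinear in the gluing conditions
\[
u_{ea}\sum_j(\tau_e)_{ij}\,y_{eja}-z_{eia}.
\]
Let $s$ be the coefficient of $\prod u_{ea}^{r_{ea}}$ in $\theta_{F_u}$. It is a linear combination of the $\theta_{F_u}$, as one sees by averaging over roots of unity of large order prime to $p$. For each $(e,a)$ it is linear in the minors of size $r_{ea}$ of $\tau_e$. This gives (i).

For diagonal $\tau_e$, there is only one way to obtain the highest weight: we must choose $y_{eia}$ for $i\leq r_{ea}$ and $z_{eia}$ for $i>r_{ea}$. These are the conditions which define the $\theta_v$. This gives (ii) up to a unit, by which we divide.
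\end{proof}

\begin{cor}\label{nodal}
Proposition~\ref{smooth} holds for all pointed stable curves over $\F$.
\end{cor}

\begin{proof}
Apply Lemma~\ref{glue}, for every $\vec\mu$, to the products of the independent theta sections given by Proposition~\ref{smooth}. We get $d_g(\vec\lambda)$ sections. Suppose they satisfy a non-trivial relation, and let $\vec\mu$ be maximal, for the dominance order, among those occurring in it. The coefficient of $\prod\tau_e^{\mu_e}$ is then a non-trivial relation among the products, which is impossible.
\end{proof}

\subsection{Local freeness and the lattice at a cusp}
A \emph{cusp} is a pointed stable curve over $\Z$ glued from copies of $(\mathbb P^1,0,1,\infty)$.

\begin{thm}\label{integral}
(i). $\cV_{\vec\lambda}$ is a vector bundle of rank $d_g(\vec\lambda)$ on $\Mb_{g,m}$ over $\Z$. Its pull-back to any reduced $\Z$-flat scheme $S$ is $\cV_{\vec\lambda}(X/S)$.

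(ii). If $X$ is a cusp, then $\Phi$ identifies $\det\cV_{\vec\lambda}(X/\Z)$ with $\det\bigoplus_{\vec\mu}\bigotimes_v\cV(X_v/\Z)$.
\end{thm}

\begin{proof}
Let $S$ be reduced and $\Z$-flat. Suppose we are given $d_g(\vec\lambda)$ sections $s_a$, and as many $S$-points $E_b$ of $\Par(X)$, such that the matrix $(s_a(E_b))$ is invertible. Then the $s_a$ form a basis of $\cV_{\vec\lambda}(X/S)$. Indeed, a section vanishing at all the $E_b$ vanishes over the generic points of $S$ by Theorem~\ref{char0}, and hence everywhere.

Such data are preserved by base change. They exist at each $\F$-point of $\Mb_{g,m}$ by Corollary~\ref{nodal}, with the $s_a$ theta sections. They extend to an \'etale neighbourhood of that point, since $\Par$ is smooth. These neighbourhoods cover $\Mb_{g,m}$, which proves (i).

For (ii), work over $R$. By what precedes, each $\cV(X_v/R)$ has a basis of theta sections. Lemma~\ref{glue} turns their products into sections on $X$ which are independent modulo $p$, and so form a basis of $\cV_{\vec\lambda}(X/R)$. By the two properties in that lemma, the matrix of $\Phi$ in these bases is unitriangular. Hence $\det\Phi$ is a unit at every prime $p$.
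\end{proof}

\section{Construction of the canonical trivialization of $\Delta$}
Let $\psi_i$ be the cotangent line at $x_i$. Near a cusp $X$ in $\Mb_{g,m}(\C)$, choose frames of $\omega$ and of the $\psi_i$, and equations $q_e$ of the branches of the boundary. We always require that, at $X$, these frames and the differentials $dq_e$ be generators over $\Z$.

\begin{thm}(Tsuchiya--Ueno--Yamada \cite{TUY})\label{tuy}
The twisted bundle
\[
\mathcal F_{\vec\lambda}=\cV_{\vec\lambda}\otimes\omega^{c/2}\otimes\bigotimes_i\psi_i^{h_{\lambda_i}}
\]
has a flat connection on $\Mb_{g,m}(\C)$ with logarithmic poles along the boundary. At a cusp $X$, sewing extends every $s\in\cV_{\vec\lambda}(X_\C)$ of colour $\vec\mu$ to a holomorphic section $\tilde s$ such that ${\rm sew}(s)=\prod q_e^{h_{\mu_e}}\tilde s$ is horizontal. In genus zero, evaluation at the trivial bundle embeds $\cV_{\vec\lambda}$ in the space of invariant tensors, and the connection becomes that of Knizhnik--Zamolodchikov.
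\end{thm}

Let $\delta$ be a boundary divisor. Choose a cusp on it and a node $e$ corresponding to it, and put $b_\delta=\sum_{\vec\mu}h_{\mu_e}\prod_v{\rm rk}\,\cV(X_v)$. By the factorization of the Verlinde numbers this depends only on $\delta$. For $m=0$ it is the number $b_i$ of the introduction. Define
\[
\Delta_{\vec\lambda}=(\det\mathcal F_{\vec\lambda})^{2n\kappa}\otimes\cO\Big(-2n\kappa\sum b_\delta\delta\Big).
\]
All the exponents are integers. So by Theorem~\ref{integral} this is a line bundle on $\Mb_{g,m}$ over $\Z$.

\begin{prop}\label{trivial}
$\Delta_{\vec\lambda}$ has a nowhere vanishing section $\eta_{\vec\lambda}$ over $\Z$. It is unique up to sign, and horizontal over $\C$.
\end{prop}

\begin{proof}
Near a cusp, take the wedge product of a sewn basis. Its $2n\kappa$-th power is a horizontal frame of $\Delta_{\vec\lambda}$. So the induced connection on $\Delta_{\vec\lambda}$ has zero residue along every boundary divisor, and is regular. The orbifold $\Mb_{g,m}(\C)$ is simply connected, because Dehn twists generate the pure mapping class group. Hence there is a global horizontal frame, which is algebraic by GAGA.

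The stack $\Mb_{g,m}$ is proper and smooth over $\Z$, with geometrically connected fibres. So a multiple of this frame is defined over $\Q$, and its divisor over $\Z$ is a sum of whole fibres. Multiplying by a rational number removes this divisor. Uniqueness holds because the global units are $\pm1$.
\end{proof}

This proves Theorem~\ref{main}~(i).

\section{The class of $\overline\Delta$ in the arithmetic Picard group}

\subsection{The flat metrics}
The modular functor defined by Theorem~\ref{tuy} is unitary. This follows from its identification in \cite{AU} with the skein-theoretic modular functor of $\mathrm{SU}(n)$. We use this fact in the following form.

\begin{thm}(Andersen--Ueno)\label{unitary}
The $\mathcal F_{\vec\lambda}$ have flat hermitian metrics over the spaces $\mathcal M_{g,m}(\C)$, compatible with renumbering the points, with the following property. At every cusp, sewn sections of different colours are orthogonal, and
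\[
\|{\rm sew}(s)\|=A\prod_e\beta(\mu_e)\cdot\|\Phi(s)\|.
\]
Here $\beta(\mu)=\beta(\mu^*)>0$ depends only on $\mu$. The constant $A>0$ depends only on the cusp, and equals $1$ in genus zero.
\end{thm}

Multiply the norm of $\mathcal F_{\vec\lambda}$ by $a^{2g-2+m}\prod\beta(\lambda_i)^{1/2}$ for a suitable $a>0$. In this way we may and shall assume that $\beta=1$, and that the generator of $\cV_{0,0,0}(\mathbb P^1/\Z)$ has norm $1$.

\begin{defn}\label{metric}
Let $g\geq2$ and $m=0$. The flat metric on $\mathcal F$ and the Hodge metric on $\omega$ give a metric on $\cV$. Let ${\rm ev}:\cV\to\cO$ be evaluation at the trivial bundle. Fix a cusp, and let $\omega_0$ be our frame of $\omega$ near it. We scale the metric so that $\|{\rm ev}\|\cdot\|\omega_0\|^{-c/2}$ tends to $1$ at this cusp.
\end{defn}

Since $h_\mu>0$ for $\mu\neq0$, only the colour $0$ contributes to this limit. So the condition says that $A=1$ at the chosen cusp. Once Theorem~\ref{main} is proved, it shows that the scaling does not depend on the cusp.

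\subsection{The arithmetic fusion algebra}
The modules $\cV_{\lambda,\mu,\nu}(\mathbb P^1/\Z)$ are now hermitian lattices. In the ring $\C[\ep]$, where $\ep^2=0$, put
\[
\widehat N(\lambda,\mu,\nu)={\rm rk}\,\cV_{\lambda,\mu,\nu}+\ep\,\widehat{\deg}\,\overline\cV_{\lambda,\mu,\nu}.
\]
This is symmetric in its three arguments.

\begin{prop}\label{state}
At any cusp where $A=1$, we have
\[
d_g(\vec\lambda)-\frac{\ep}{2n\kappa}\log\|\eta_{\vec\lambda}\|=\sum_{\vec\mu}\prod_v\widehat N(\text{the three weights on }X_v).
\]
\end{prop}

\begin{proof}
The norm of $\eta_{\vec\lambda}$ is constant, since $\eta_{\vec\lambda}$ is horizontal. Take a basis $(s_a)$ of $\cV_{\vec\lambda}(X_\C)$, adapted to the colours, whose wedge product generates $\det\cV_{\vec\lambda}(X/\Z)$. The horizontal section $(\bigwedge_a{\rm sew}(s_a))^{2n\kappa}$ is a generator over $\Z$ at the cusp, so it equals $\pm\eta_{\vec\lambda}$. By Theorems~\ref{unitary} and \ref{integral}~(ii), $-\log\|\bigwedge_a{\rm sew}(s_a)\|$ is the degree of the orthogonal sum $\bigoplus_{\vec\mu}\bigotimes_v\overline\cV(X_v/\Z)$. Finally, ${\rm rk}+\ep\,\widehat{\deg}$ is additive for orthogonal sums and multiplicative for tensor products.
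\end{proof}

Apply this to the three cusps of $\Mb_{0,4}$. It shows that the commutative product
\[
[\lambda][\mu]=\sum_\nu\widehat N(\lambda,\mu,\nu^*)[\nu]
\]
on $\bigoplus_{\lambda\in P_k}\C[\ep][\lambda]$ is associative. The weights $(0,0,\lambda,\lambda^*)$ give $\widehat N(0,\lambda,\lambda^*)=1$, so $[0]$ is the unit. Let $\mathrm{t}$ be the linear form which takes the coefficient of $[0]$. Then $\mathrm t([\lambda][\mu])=\delta_{\mu,\lambda^*}$ and $\mathrm t([\lambda][\mu][\nu])=\widehat N(\lambda,\mu,\nu)$.

Modulo $\ep$ this is the usual fusion algebra. It is semisimple, and generated by the $[\varpi_r]$. So our algebra is generated by the $[\varpi_r]$ too, and has a basis of idempotents indexed by $\xi\in\rho+P_k$. Let $\widehat w_\xi$ be the values of $\mathrm t$ on these idempotents.

For $m=0$ we evaluate the sum in Proposition~\ref{state} in this basis. Each of the $2g-2$ components contributes $\widehat w_\xi$, and each of the $3g-3$ nodes contributes $\widehat w_\xi^{-1}$. Hence
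\begin{equation}\label{sum}
d-\frac{\ep}{2n\kappa}\log\|\eta\|=\sum_\xi\widehat w_\xi^{\,1-g}.
\end{equation}

For $1\leq r<n$, consider the commuting matrices
\[
N_r+\ep D_r=\big(\widehat N(\lambda,\varpi_r,\nu^*)\big)_{\lambda,\nu\in P_k}.
\]
By the Pieri rule, $N_r(\lambda,\nu)=1$ if $\nu=\lambda+e_I$ with $|I|=r$. All the other entries of $N_r$ and of $D_r$ vanish. The number $\widehat w_\xi$ is the $(0,0)$ entry of a joint spectral projector of these matrices. So it does not change if we rescale the matrices, or conjugate all of them by one diagonal matrix.

\subsection{A hypergeometric computation}
Let $G$ be the odd function on $\Z/\kappa$ with $G(0)=0$ and
\[
G(j)=\log\frac{\Gamma(j/\kappa)}{\Gamma(1-j/\kappa)}\qquad(0<j<\kappa).
\]

\begin{prop}\label{square}
Let $i<j$, and suppose that $\lambda$, $\lambda+e_i$ and $\lambda+e_j$ lie in $P_k$. Put $\nu=\lambda+e_i+e_j$ and $x=(\lambda+\rho,e_i-e_j)$. Then
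\begin{multline*}
D_1(\lambda,\lambda+e_i)+D_1(\lambda+e_i,\nu)-D_1(\lambda,\lambda+e_j)-D_1(\lambda+e_j,\nu)\\
=\tfrac12\big(G(x+1)+G(x-1)-2G(x)\big).
\end{multline*}
\end{prop}

\begin{proof}
We have $\nu\in P_k$ and $2\leq x\leq\kappa-2$. Let $V$ be the standard representation, with basis $(v_a)$, and let $w_\lambda$ denote a highest weight vector of $V_\lambda$.

An element of $\cV_{\lambda,\varpi_1,(\lambda+e_a)^*}(\mathbb P^1_\Q)$ is an intertwiner $V_{\lambda+e_a}\to V_\lambda\otimes V$. Evaluate it at the trivial bundle, with opposite flags at the two outer points. The result is the coefficient of $w_\lambda\otimes v_a$ in the image of $w_{\lambda+e_a}$. The locus of such flagged bundles is open, and dense in every fibre of $\Par$ over $\Z$. So the generator of the lattice is the intertwiner for which this coefficient is $\pm1$. We take it to be $1$.

Now put the weights $\lambda,\varpi_1,\varpi_1,\nu^*$ at $0,z,1,\infty$. The space of blocks is the whole two-dimensional space ${\rm Hom}_{\SL_n}(V_\nu,V_\lambda\otimes V\otimes V)$. For $a=i,j$, let $\phi_a$ be the composite of the two generators through $V_{\lambda+e_a}$. At the cusp $z=0$, $\Phi(\phi_a)$ is the product of these generators. So the left-hand side of our formula is $-\frac12\log(H_i/H_j)$, where $H_a=\|{\rm sew}(\phi_a)\|^2$.

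The coefficient of $w_\lambda$ in $\phi_j(w_\nu)$ is $v_j\otimes v_i$. In $\phi_i(w_\nu)$ it is $v_i\otimes v_j$ plus a multiple of $v_j\otimes v_i$. So if $\sigma$ is the flip of $V\otimes V$, then $\sigma\phi_j-\phi_i$ is a multiple of $\phi_j$. The Casimir tensor $Y$ of $\mathfrak{gl}_n$ on $V_\lambda\otimes V$ acts on $\phi_a$ by $\lambda_a+1-a$. The operator $\sigma Y\sigma+\sigma$ is diagonal in the same basis, with the two eigenvalues interchanged. Together with $\sigma^2=1$ this gives
\[
\sigma\phi_j=\phi_i+x^{-1}\phi_j,\qquad\sigma\phi_i=-x^{-1}\phi_i+(1-x^{-2})\phi_j.
\]

Put $t=1/\kappa$ and $s=x/\kappa$. After multiplying the solutions by real powers of $z$ and $1-z$, the Knizhnik--Zamolodchikov equation for $\Psi=\Psi_i\phi_i+\Psi_j\phi_j$ becomes
\[
\Psi'=\frac{s}{z}\Psi_i\phi_i+\frac{t(\sigma-1)}{z-1}\Psi .
\]
The sewn solutions are those asymptotic to $z^s\phi_i$ and to $\phi_j$, in the sense of Frobenius. Define $u$ by $(1-z)u=(1+x^{-1})\Psi_i-\Psi_j$, and put $\partial=z\,d/dz$. The equation reads
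\[
(\partial-s)\Psi_i=tzu,\qquad\partial\Psi_j=-t(1-x^{-1})zu .
\]
Hence $\partial(\partial-s)u=(\partial+t)(\partial+t-s)(zu)$. The two sewn solutions therefore give
\begin{align*}
u_i&=(1+x^{-1})\,z^s\,{}_2F_1(1+t,1+t+s;1+s;z),\\
u_j&=-{}_2F_1(1+t,1+t-s;1-s;z).
\end{align*}

At $z=1$ the exponents are $0$ and $-1-2t$, and their difference is not an integer. Let $\ell,\ell'$ be the linear forms which take the leading coefficients of the two corresponding parts of a solution. They are eigenvectors of the monodromy with distinct eigenvalues, so they are orthogonal. As their values on $u_i,u_j$ are real, this means that
\[
\ell(u_i)\ell'(u_i)/H_i+\ell(u_j)\ell'(u_j)/H_j=0.
\]
By Gauss's connection formula, the product of the two leading coefficients of ${}_2F_1(1+t,1+t\pm s;1\pm s;z)$ is
\[
\frac{\Gamma(1+2t)\Gamma(-1-2t)}{\Gamma(1+t)\Gamma(-t)}\cdot\frac{\Gamma(1\pm s)^2}{\Gamma(\pm s-t)\Gamma(1+t\pm s)}.
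\]
Since $1+x^{-1}=(s+t)/s$, we conclude that
\begin{align*}
\frac{H_i}{H_j}&=-\frac{(s+t)^2}{s^2}\cdot\frac{\Gamma(1+s)^2\,\Gamma(-s-t)\,\Gamma(1+t-s)}{\Gamma(1-s)^2\,\Gamma(s-t)\,\Gamma(1+t+s)}\\
&=\exp\big(2G(x)-G(x+1)-G(x-1)\big).\qedhere
\end{align*}
\end{proof}

\subsection{Rigidity of the Pieri matrices}
We show that Proposition~\ref{square} determines all the $D_r$, up to rescaling and diagonal conjugation. Picture $\lambda=\sum\varpi_{r_a}\in P_k$ as $k$ chips placed at the points $r_a$ of the circle $\Z/n$. Adding $e_i$ moves a chip from $i-1$ to $i$. Adding $e_I$ moves one chip from $p$ to $q$ for each maximal cyclic interval $\{p+1,\dots,q\}$ of $I$. The result lies in $P_k$ exactly when the required chips are present.

\begin{lem}\label{closed}
Let $D$ be a function on the moves $\lambda\to\lambda+e_i$ in $P_k$. Suppose that its sums along the two sides of every square in Proposition~\ref{square} agree. Then $D(\lambda,\nu)=b(\nu)-b(\lambda)+b'$ for some function $b$ and some constant $b'$.
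\end{lem}

\begin{proof}
Suppose that the step $e_j$ is allowed at the start of a path and occurs in it. Then it stays allowed until its first occurrence, so it can be brought to the front through squares. By induction, the sum of $D$ along a path depends only on its origin and on how often each step occurs.

A closed path uses all the steps equally often. Sending one chip around the circle gives a closed path with each step used once. The sum $nb'$ along such a path does not depend on the origin, since every move lies on one of them. So $D-b'$ has sum zero along all closed paths. Any weight can be reached from any other, and the lemma follows.
\end{proof}

\begin{lem}\label{commutant}
Let $M$ be a matrix which vanishes wherever $N_r$ does, and which commutes with $N_1$. Then $M$ is a multiple of $N_r$.
\end{lem}

\begin{proof}
The matrix $N_1$ is normal, its transpose being $N_{n-1}$. So $M$ commutes with $N_1^{\rm T}$ as well.

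Suppose that $e_I$ can be added to both $\lambda$ and $\lambda+e_i$. We claim that
\[
M(\lambda,\lambda+e_I)=M(\lambda+e_i,\lambda+e_i+e_I).
\]
For $i\in I$ this is the entry $(\lambda,\lambda+e_i+e_I)$ of the relation $[M,N_1]=0$. For $i\notin I$ it is the entry $(\lambda+e_i,\lambda+e_I)$ of the relation $[M,N_1^{\rm T}]=0$. So the chips which $e_I$ does not need can be moved freely, and $M(\lambda,\lambda+e_I)=m(I)$ depends only on $I$.

Let $\{p+1,\dots,q\}$ be a longest interval of $I$, and put $I^+=I\cup\{p\}$. Choose $\lambda$ with all the unneeded chips at $q$. Put $\lambda'=\lambda-e_p$ and $\nu=\lambda+e_I$. The entry $(\lambda',\nu)$ of $[M,N_1]=0$ reads
\[
\sum_{i\in I^+,\ \lambda'+e_i\in P_k}m(I^+\setminus i)=\sum_{i\in I^+,\ \nu-e_i\in P_k}m(I^+\setminus i).
\]
Among the indices $p,\dots,q$, only $p$ occurs on the left and only $q$ on the right. So $m(I)-m(I^+\setminus q)$ is a combination of values of $m$ on sets with a longer interval. Note that $I^+\setminus q$ is obtained from $I$ by shifting the chosen interval back by one step.

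If $I$ is a single interval there are no other terms. Thus $m$ is constant on intervals, and after subtracting a multiple of $N_r$ we may assume that it is zero there. We now use descending induction on the length of the longest interval. By the induction hypothesis, $m(I)$ does not change when this interval is shifted back. We shift it until it merges with another one, and conclude that $m(I)=0$.
\end{proof}

\subsection{The norm of the canonical trivialization}
For $y,y'\in P$, put
\[
\mathsf m(y,y')=\frac14\sum_{\alpha>0}(y'-y,\alpha)\Big(G\big((y',\alpha)\big)-G\big((y,\alpha)\big)\Big),
\]
and define matrices $M_r(\lambda,\nu)=N_r(\lambda,\nu)\,\mathsf m(\lambda+\rho,\nu+\rho)$.

\begin{prop}\label{model}
The matrices $N_r+\ep M_r$ commute. The $(0,0)$ entries of their joint spectral projectors are the numbers
\[
\sS(\xi)^2+\ep\,\sS(\xi)\sum_{\alpha>0}\sum_af(a)\,\sS(\xi+a\alpha)\cot\frac{\pi((\xi,\alpha)+a)}{\kappa}\qquad(\xi\in\rho+P_k),
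\]
where $a$ runs as in (\ref{const}).
\end{prop}

\begin{proof}
Identify functions on $\rho+P_k$ with functions on $P$ which are anti-invariant under the affine Weyl group of level $\kappa$. The function $\mathsf m$ is invariant under this group, because $G$ is odd and $\kappa$-periodic. If $y\in\rho+P_k$, then $y+e_I$ lies in $\rho+P_k$ or on a wall. So our matrices are the restrictions of the operators
\[
N_ru(y)=\sum_{|I|=r}u(y+e_I),\qquad M_ru(y)=\sum_{|I|=r}\mathsf m(y,y+e_I)\,u(y+e_I).
\]

For $\xi\in P$, put $p_\xi(y)=e^{2\pi i(\xi,y)/\kappa}$, and define
\[
\chi_r(\xi)=\sum_{|I|=r}p_\xi(e_I),\qquad\chi_r^\alpha(\xi)=\sum_{|I|=r}(\alpha,e_I)\,p_\xi(e_I).
\]
Then $N_rp_\xi=\chi_r(\xi)p_\xi$. Finite Fourier inversion gives $G(j)=-2i\sum_{a=1}^{\kappa-1}f(a)e^{2\pi iaj/\kappa}$, and therefore
\[
M_rp_\xi=-\frac i2\sum_{\alpha>0}\sum_{a=1}^{\kappa-1}f(a)\big(\chi_r^\alpha(\xi+a\alpha)-\chi_r^\alpha(\xi)\big)\,p_{\xi+a\alpha}.
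\]

The weights $e_I$ with $(\alpha,e_I)\neq0$ come in pairs $\gamma\pm\alpha/2$ with $\gamma\perp\alpha$. So along a line parallel to $\alpha$ we have
\[
\chi_r=B_0+B_1\cos\theta,\qquad\chi_r^\alpha=iB_1\sin\theta,
\]
with constants $B_0,B_1$, where $\theta=\pi(\xi,\alpha)/\kappa$. Adding $a\alpha$ to $\xi$ adds $2\pi a/\kappa$ to $\theta$. If $(\xi,\alpha)+a\not\equiv0\bmod\kappa$, it follows that
\[
\chi_r^\alpha(\xi+a\alpha)-\chi_r^\alpha(\xi)=i\cot\frac{\pi((\xi,\alpha)+a)}{\kappa}\,\big(\chi_r(\xi)-\chi_r(\xi+a\alpha)\big).
\]
For the remaining value of $a$ we have $p_{\xi+a\alpha}=p_{s_\alpha\xi}$, where $s_\alpha$ is the reflection in $\alpha$.

Put $u_\xi=\sum_{w\in\mathfrak S_n}{\rm sgn}(w)\,p_{w\xi}$. For $\xi\in\rho+P_k$, put
\[
u'_\xi=\frac12\sum_{\alpha>0}\sum_af(a)\cot\frac{\pi((\xi,\alpha)+a)}{\kappa}\,u_{\xi+a\alpha},
\]
with $a$ as in (\ref{const}). Antisymmetrizing the identities above, we find that
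\[
M_ru_\xi\equiv(\chi_r(\xi)-N_r)\,u'_\xi\pmod{\C u_\xi}.
\]
So $u_\xi+\ep u'_\xi$ is an eigenvector of $N_r+\ep M_r$ for every $r$. On $\rho+P_k$, the $u_\xi$ form an orthogonal basis with squared norms $n\kappa^{n-1}$. Hence the matrices commute.

The function $\mathsf m$ is real and symmetric, so the adjoint of $N_r+\ep M_r$ is $N_{n-r}+\ep M_{n-r}$. The joint spectral projectors are therefore orthogonal.

Moreover $u'_\xi\perp u_\xi$. Indeed, the coordinates of $\xi$ are distinct modulo $\kappa$. So $\xi+a\alpha$ lies in the affine Weyl orbit of $\xi$ only if $a\equiv0$ or $a\equiv-(\xi,\alpha)$, and both values are excluded. Thus the required entry is
\[
|u_\xi(\rho)+\ep u'_\xi(\rho)|^2/(n\kappa^{n-1}).
\]
By the Weyl denominator formula, $u_\xi(\rho)=i^{n(n-1)/2}(n\kappa^{n-1})^{1/2}\sS(\xi)$ for all $\xi\in P$. This gives the statement.
\end{proof}

\begin{proof}(of Theorem~\ref{main}~(ii))
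Consider a square as in Proposition~\ref{square}. The pairing with a positive root other than $e_i-e_j$ is changed by at most one of the two steps. So such a root contributes equally to the sums of $M_1$ along the two sides. The root $e_i-e_j$ contributes $\frac12(G(x+1)-G(x))$ to the first side and $\frac12(G(x)-G(x-1))$ to the second. Hence $D_1-M_1$ satisfies the hypothesis of Lemma~\ref{closed}.

After a diagonal conjugation and a rescaling, neither of which changes the $\widehat w_\xi$, we may thus assume that $D_1=M_1$. Both $N_r+\ep D_r$ and $N_r+\ep M_r$ then commute with $N_1+\ep M_1$. So $D_r-M_r$ commutes with $N_1$, and it is a multiple of $N_r$ by Lemma~\ref{commutant}.

The $\widehat w_\xi$ are therefore the numbers computed in Proposition~\ref{model}. Substituting them in (\ref{sum}) and taking the coefficient of $\ep$, we obtain $-\log\|\eta\|=2n\kappa\,C(n,k,g)$.
\end{proof}

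\begin{rem}
The example of the introduction can be checked by hand. For $n=2$ and $k=3$, the matrix $N_1+\ep M_1$ is proportional to the symmetric tridiagonal matrix with off-diagonal entries $1,\ 1+\ep v,\ 1$, where $v=\frac14(G(1)-3G(2))$. Its weights are
\[
\widehat w=\frac{1}{5\pm\sqrt5}\Big(1-\frac{1\pm\sqrt5}{5}\,\ep v\Big),
\]
each occurring twice. For $g=2$ this gives $\sum\widehat w^{-1}=20+8\ep v$. So $d=20$ and $C(2,3,2)=2G(1)-6G(2)$.
\end{rem}

\end{document}
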